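\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=*}
\numberwithin{equation}{section}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Map}{Maps}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Bun}{Bun}
\newcommand{\K}{\mathrm{K}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\MUP}{\mathrm{MUP}}
\newcommand{\mup}{\mathrm{mup}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Otop}{\OO^{\mathrm{top}}}
\newcommand{\Mell}{\mathcal{M}_{\mathrm{ell}}}
\newcommand{\RA}{\mathcal{R}_A}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bZ}{\mathbf{Z}}
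\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Gmh}{\widehat{\mathbf{G}}_m}
\newcommand{\Gah}{\widehat{\mathbf{G}}_a}
\newcommand{\GL}{\mathrm{GL}}

\title{Bott periodization and topological modular forms via Igusa curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bouaziz and Khan attach to a $1$-dimensional commutative group scheme $A$ an
$E_\infty$-ring $\K_A$, obtained by inverting a Bott class in the functions on
$\Omega^2A$. They identify it with $\KU$ for the multiplicative group and with
$\Otop$ for the universal elliptic curve, by reducing to Snaith's theorem and to
Lurie's form of the Goerss--Hopkins--Miller theorem. We give a short proof that
quotes neither, and so reproves both.

After base change to periodic complex bordism, the elliptic case comes down to the
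discreteness of one connective ring. This can be tested height by height. In
characteristic $p$ it follows from two facts: $p$ is invertible on
$E/E[p^\infty]$, and Igusa varieties of infinite level are perfect.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We give a direct proof of the theorem of Bouaziz and Khan \cite{BK} that their loop
cohomology, evaluated at a point and Bott-periodized, yields complex K-theory and
topological modular forms.

\subsection{Overview}

\subsubsection{The ring $\K_A$}\label{sssec:KA}
We recall the definition from \cite[\S 8.1]{BK}. Let $A$ be a $1$-dimensional
commutative group scheme over a connective $E_\infty$-ring $R$. Put
\[
  \RA := \OO(\Omega A), \qquad
  \Lambda := \OO(\Omega^2A) \simeq R\otimes_{\RA}R,
\]
and let $\cI$ and $\bar\Lambda$ be the fibres of their augmentations to $R$. The
$R$-module $\cI$ is invertible, and the \emph{Bott class} is the composite
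\[
  \beta_A : \cI[1] \longrightarrow (R\otimes_{\RA}\cI)[1] \simeq \bar\Lambda
  \longrightarrow \Lambda .
\]
One sets $\K_A := \Lambda[\beta_A^{-1}]$.

The construction commutes with base change, so it applies to the universal curve
$\mathcal{E}$ over the spectral moduli stack $\Mell$ of strict elliptic curves. The
result is a quasi-coherent algebra $\K_{\mathcal{E}/\Mell}$. We view it as a sheaf of
$E_\infty$-rings on the \'etale site of the classical truncation $\Mell^\heartsuit$.

\subsubsection{The theorem}
An \emph{elliptic spectrum} for a classical elliptic curve $E_0$ over $R_0$ is an
even, weakly $2$-periodic ring spectrum $K$ with isomorphisms $\pi_0K\simeq R_0$ and
$\Spf K^0(\CP^\infty)\simeq\widehat{E}_0$.

\begin{theorem}\label{thm:main}\leavevmode
\begin{enumerate}
\item For $\Gm$ over the sphere spectrum, there is a canonical isomorphism of
$E_\infty$-rings $\K_{\Gm}\simeq\KU$.
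\item The value of $\K_{\mathcal{E}/\Mell}$ on an \'etale map
$\Spec R_0\to\Mell^\heartsuit$ is naturally an elliptic spectrum for the curve that
it classifies. The sheaf $\K_{\mathcal{E}/\Mell}$ is canonically the structure sheaf
of the moduli stack of oriented elliptic curves. Thus
\[
  \K_{\mathcal{E}/\Mell}\simeq\Otop, \qquad
  \Gamma(\Mell^\heartsuit,\K_{\mathcal{E}/\Mell})\simeq\mathrm{TMF}.
\]
\end{enumerate}
\end{theorem}

These are the theorems of \cite[\S\S 8.3--8.4]{BK}. The first sentence of (ii) is the
defining property of $\Otop$, and the existence of a sheaf with this property is the
Goerss--Hopkins--Miller theorem. The second sentence gives the canonical isomorphism
with Lurie's model of $\Otop$, which is the model used in the proof in \cite{BK}. Any
other model is equivalent to it, noncanonically, by \cite[Thm.~A]{Davies}.

\subsubsection{Scope}
The paper \cite{BK} is foundational and does not label a main theorem. We take it to
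be Theorem~\ref{thm:main}, the result with which its abstract concludes.
Appendix~\ref{app} gives short proofs of two other theorems featured in its
introduction. We do not revisit the construction of equivariant loop cohomology, its
formal properties, or its comparison with de Rham and cyclic homology.

\subsection{The method}

The spectrum $\K_A$ is complex orientable by construction. Its homotopy groups can
therefore be read off from those of $\K_A\otimes\MUP$, where $\MUP$ is periodic
complex bordism. That tensor product is a localization of the connective ring which
classifies isomorphisms from Quillen's formal group to $\widehat{A}$. It is enough to
show that this ring becomes discrete over the Lazard ring.

Discreteness can be tested on height strata. For the universal elliptic curve this
leaves three formal groups: $\Gah$ over $\bQ$, and one each of heights $1$ and $2$
over $\bF_p$. A single formula for the cotangent complex (Lemma~\ref{lem:tangent})
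handles all three. It involves only automorphisms of \emph{trivial} deformations, so
we never have to construct a deformation.

\subsection{Related work}

The proof in \cite{BK} has two steps. The first is a homotopy between $\beta_A$ and
Lurie's Bott map \cite[\S 8.2]{BK}. The second is an appeal to \cite{Snaith} for (i),
and to the proof of \cite[Thm.~7.0.1]{Ell2} for (ii). For the first step it suffices
that the two classes agree up to a unit, which takes a few lines
(Lemma~\ref{lem:bott}).

The difficulty lies in the second step. Lurie completes $\Mell$ at closed points and
applies the spectral Serre--Tate theorem \cite[\S 7]{Ell1}. He then uses spectral
deformation rings of $p$-divisible groups, the $K(n)$-local theory of Lubin--Tate
spectra, and a passage from connected to general $p$-divisible groups
\cite[\S\S 3, 5, 6]{Ell2}. The older construction of $\Otop$ uses obstruction theory
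and chromatic gluing \cite[Chap.~12]{DFHH}. None of these tools is needed here.

The ingredients of our proof have known sources. The Quillen formal group and its
relation to $\Omega^2A$ are Lurie's \cite[Props.~4.3.21, 4.3.23]{Ell2}, and we reprove
the part that we use. The closest precedent for the whole argument is
\cite[\S 5.4]{Ell2}, where Lubin--Tate spectra are computed by smashing $K(n)$-locally
with $\MUP$ and exploiting perfectness. The role of $\MUP$ as an atlas for oriented
formal groups is developed by Gregoric \cite{Gregoric}. Our proof of (i) is
essentially the one that Mathew \cite{Mathew} attributes to Hopkins.

In \S\ref{sec:elliptic}, the induction along $p,v_1$ follows Landweber
\cite{Landweber}. The use of $p$-divisibility is Drinfeld's rigidity argument
\cite[\S 1]{Katz}, the perfectness of Igusa varieties is due to Caraiani and Scholze
\cite[\S 4.3]{CS}, and the weight argument is of a kind that goes back to Breen
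\cite{Breen}. What is new, to our knowledge, is the reduction of the integral theorem
to discreteness on height strata, with no completion, and the proof of that
discreteness.

\subsection{Contents}

In \S\ref{sec:bott} we compare the Bott classes and find the formal group of $\K_A$.
In \S\ref{sec:MUP} we compute $\K_A\otimes\MUP$ and prove part (i) of
Theorem~\ref{thm:main}. Part (ii) is proved in \S\ref{sec:elliptic}.
Appendix~\ref{app} is independent of the rest.

\subsection{Conventions and notation}

\subsubsection{}
Rings are $E_\infty$-rings, schemes are spectral, and tensor products are derived. An
unadorned tensor product of rings is over the sphere $\bS$. Gradings are homological,
and $P/a$ is the cofibre of multiplication by $a$ on a module $P$. We write $\LL$ for
the $E_\infty$ cotangent complex.

\subsubsection{}
Commutative groups are strict. A \emph{commutative group} $H$ over a connective ring
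$B$ is a functor from connective $B$-algebras to connective $\bZ$-modules.
Equivalently, it is a product-preserving functor $M\mapsto H^M:=\Hom(M,H)$ from
$\mathrm{Lat}^{\mathrm{op}}$ to prestacks, where $\mathrm{Lat}$ is the category of
finite free abelian groups \cite[\S 1.2]{Ell1}. Homomorphisms are natural
transformations, so
\begin{equation}\label{eq:end}
  \Hom(H,A)\simeq\int_{M\in\mathrm{Lat}}\Map(H^M,A^M).
\end{equation}
Since $\mathrm{Lat}$ has a zero object, pointed maps may be used instead. In
particular, $\Hom(H,A)$ is a limit of spaces $\Map_*(H^r,A)$.

\subsubsection{}
Besides the classical geometry of elliptic curves and Bott periodicity, we use the
following results.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item\label{in:moduli}
Strict elliptic curves over connective rings are classified by a spectral
Deligne--Mumford stack $\Mell$, whose truncation is the classical moduli stack
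\cite[Thm.~2.4.1]{Ell1}. This is already needed to state the theorem.

\item\label{in:MUP}
The ring $\MUP$ has $\pi_*\MUP=L[u^{\pm1}]$, where $L$ is the Lazard ring. We have
$\MUP^0(\CP^\infty)=L[[x]]$ with the universal formal group law $F_L$, and
$x|_{\CP^1}=u$. Let $K$ be a ring with a class $y\in\widetilde{K}^0(\CP^\infty)$ that
restricts to a unit in $\pi_2K$. Then
\[
  \pi_*(K\otimes\MUP)=(\pi_*K)[c_0^{\pm1},c_1,c_2,\dots],
  \qquad y=\textstyle\sum_i c_ix^{i+1}.
\]
These are the periodic forms of \cite[Part~II, \S\S 4, 6, 8]{Adams}.

\item\label{in:Lazard}
Over a discrete $\bQ$-algebra, every formal group law is isomorphic to $\Gah$. Over a
discrete $\bF_p$-algebra, two laws of the same exact finite height become isomorphic
after a faithfully flat extension (Lazard; see \cite[Lecture~14]{Chrom}).

\item\label{in:cot}
Let $J$ be a connective algebra over a field $k$, and $B=\pi_0J$. The map
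$\LL_{J/k}\otimes_JB\to\LL_{B/k}$ is bijective on $\pi_0$. If it is invertible, then
$J$ is discrete \cite[\S 7.4.3]{HA}.

\item\label{in:perfect}
For maps $B\leftarrow C\to B'$ of perfect $\bF_p$-algebras, $B\otimes_CB'$ is discrete
\cite[Lem.~3.16]{BS}. Taking $B'=B$ and $C=B\otimes_{\bF_p}B$ gives
$B\otimes_CB\simeq B$, and hence $\LL_{B/\bF_p}\simeq\LL_{B/C}[-1]\simeq0$.
\end{enumerate}

\section{The Bott class}\label{sec:bott}

In this section and the next, $A$ is a flat separated commutative group scheme over a
connective ring $R$. We assume that its truncation $A_0$ is smooth of relative
dimension $1$ over $R_0:=\pi_0R$. We abbreviate $K:=\K_A$.

\subsection{Comparison of Bott classes}

\subsubsection{}\label{sssec:coord}
Zariski-locally on $\Spec R$, the zero section lies in an affine open
$U\subseteq A$ on which its ideal is freely generated by a function
$t\in\pi_0\OO(U)$. We assume from now on that such a \emph{coordinate} $(U,t)$ is
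given. By flatness, $R\simeq\OO(U)/t$. Hence $\RA=R\otimes_{\OO(U)}R$ is
$R\oplus R[1]$ as a module, and $\cI\simeq R[1]$. We may thus regard $\beta_A$ as an
element of $\pi_2\bar\Lambda$.

\subsubsection{}
For a connective $R$-algebra $T$, the function $t$ gives a pointed map
$U(T)\to\Omega^\infty T$, and so a map
\[
  \Omega^2t:\Map_R(\Lambda,T)=\Omega^2U(T)\longrightarrow\Omega^{\infty+2}T .
\]
Let $b\in\pi_2\Lambda$ be the image of $\mathrm{id}_\Lambda$. It lies in
$\pi_2\bar\Lambda$, because the augmentation classifies the constant loop. Up to sign,
$b$ is the value on $dt$ of Lurie's Bott map \cite[Constr.~4.3.7]{Ell2}. An orientation
in his sense is a point of $\Omega^2A$ whose Bott map is invertible, so
$\Lambda[b^{-1}]$ classifies orientations of $A$.

\begin{lemma}\label{lem:bott}
The classes $\beta_A$ and $b$ differ by a unit of $R_0$. In particular,
$K=\Lambda[b^{-1}]$.
\end{lemma}

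\begin{proof}
Since $\cI\simeq R[1]$ and $\pi_0\RA=R_0$, the map $\cI\to R\otimes_{\RA}\cI$ is
bijective on $\pi_1$. So $\pi_2\bar\Lambda$ is free of rank one on $\beta_A$, and
$b=a\beta_A$ for some $a\in R_0$.

Let $\kappa$ be a residue field of $R_0$, and let $T=\kappa\oplus\kappa[2]$ be the
trivial square-zero extension. Its double loop object in augmented $\kappa$-algebras is
the ring of dual numbers. Thus $\Omega^2U(T)$ is the tangent line of $A_\kappa$ at the
origin, and $\Omega^2t$ is $dt$. As $dt\neq0$, some $R$-algebra map $\Lambda\to T$
sends $b$ to a nonzero element of $\pi_2T=\kappa$. Hence $a$ is nonzero in every
residue field.
\end{proof}

\subsection{The formal group}

\subsubsection{}
Regard $\CP^\infty$ as the commutative group $\bZ[2]$, so that
$\Omega^2A(T)=\Hom(\CP^\infty,A(T))$. Let $\chi:\CP^\infty\to A(\Lambda)$ be the
universal homomorphism. It lands in $U(\Lambda)$ because $\CP^\infty$ is connected. Put
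\[
  y:=t\circ\chi\in\widetilde{\Lambda}^0(\CP^\infty).
\]
By definition, $y|_{\CP^1}=b$.

\begin{lemma}\label{lem:fg}
The homomorphism $\chi$ induces an isomorphism of formal groups
$\Spf K^0(\CP^\infty)\simeq\widehat{A}_0\otimes_{R_0}\pi_0K$.
\end{lemma}

\begin{proof}
As $b$ is a unit in $K$, the class $b^{-1}y$ is a complex orientation. Hence
$K^0((\CP^\infty)^r)=(\pi_0K)[[y_1,\dots,y_r]]$. Pullback along $\chi^r$ is an
$R_0$-algebra map to this ring from the functions near the zero section of $A_0^r$. It
sends $t_i$ to $y_i$, so it sends every function to its Taylor series. Apply this to
$t\circ m$, where $m$ is the addition of $A$. Since $\chi$ is a homomorphism, the group
law of $K$ in the coordinate $y$ is that of $A_0$ in the coordinate $t$.
\end{proof}

\section{Base change to periodic bordism}\label{sec:MUP}

\subsection{Isomorphisms of formal groups}

\subsubsection{}
By a \emph{formal group} over a connective ring $B$ we mean a commutative group $F$
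with a presentation $F\simeq\varinjlim_n\Spec D_n$ as a pointed prestack. Here each
$D_n$ is a finite free $B$-algebra, and $\pi_0D_n=(\pi_0B)[x]/(x^{n+1})$ compatibly in
$n$. The notion is stable under base change. If $B$ is discrete, then so are all the
$D_n^{\otimes r}$, and $F$ amounts to a classical formal group law.

\begin{lemma}\label{lem:affine}
The functor $T\mapsto\Hom(F_T,A_T)$ on connective $R\otimes B$-algebras is
corepresented by a connective ring $C(F)$.
\end{lemma}

\begin{proof}
By \eqref{eq:end}, it is a limit of functors
\[
  T\longmapsto\Map_*\bigl(\Spec(D\otimes_BT),A_T\bigr), \qquad D=D_n^{\otimes r}.
\]
The scheme $\Spec(D\otimes_BT)$ has the same points as $\Spec T$, so a pointed map
lands in $U_T$. The displayed space is therefore the fibre of
$U(D\otimes_BT)\to U(T)$. Since $U$ is affine and $D$ is finite free, this functor of
$T$ is accessible and preserves limits. It is thus corepresentable, and so is any limit
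of such functors.
\end{proof}

\subsubsection{}\label{sssec:I}
Let $\phi$ be the universal homomorphism. Write $\phi^*t=\sum_ic_ix^{i+1}$ with
$c_i\in\pi_0C(F)$, and set
\[
  I(F):=C(F)[c_0^{-1}].
\]
The discrete ring $\pi_0I(F)$ classifies isomorphisms $F\simeq\widehat{A}_0$ of
classical formal groups. For any map $B\to B'$ of connective rings we have
\begin{equation}\label{eq:bc}
  I(F_{B'})\simeq I(F)\otimes_BB'.
\end{equation}

\subsection{The Quillen formal group}

\subsubsection{}
Put $\mup:=\tau_{\geq0}\MUP$, so that $\mup/u\simeq L$. For a finite complex $X$, put
$D_X:=\tau_{\geq0}(\MUP^X)$. If $X$ has only even cells, then $\MUP^X$ is a finite free
$\MUP$-module on generators of degree zero. In that case $D_X$ is finite free over
$\mup$, and for any $\MUP$-algebra $T'$ with connective cover $T$ we have
\begin{equation}\label{eq:DX}
  D_X\otimes_{\mup}T\simeq\tau_{\geq0}(T'^X)\simeq\tau_{\geq0}(T^X).
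\end{equation}
Taking $T'=\MUP^Y$ gives $D_X\otimes_{\mup}D_Y\simeq D_{X\times Y}$.

Extend the functor $X\mapsto\Spec D_X$ to all spaces by filtered colimits. By the last
formula it preserves finite powers of $\CP^\infty$. It therefore takes the commutative
group $\CP^\infty$ to a formal group
\[
  Q=\varinjlim_n\Spec D_{\CP^n}
\]
over $\mup$. By \ref{in:MUP}, the base change of $Q$ to $L$ is $F_L$. Evaluation at
points defines a homomorphism $\iota:\CP^\infty\to Q(\mup)$.

\begin{proposition}\label{prop:MUP}
There are isomorphisms of $R\otimes\MUP$-algebras
\[
  \Lambda\otimes\MUP\simeq C(Q)[u^{-1}], \qquad K\otimes\MUP\simeq I(Q)[u^{-1}],
\]
under which $y=\sum_ic_ix^{i+1}$.
\end{proposition}

\begin{proof}
Let $T'$ be an $R\otimes\MUP$-algebra with connective cover $T$. Let $X$ be a
connected pointed finite complex with even cells. Since $U$ is affine, \eqref{eq:DX}
gives
\[
  \fib\bigl(U(D_X\otimes_{\mup}T)\to U(T)\bigr)
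  \simeq\Map_*(X,U(T))\simeq\Map_*(X,A(T)).
\]
Take $X=(\CP^n)^r$ and pass to the limit over $n$. We find that restriction along
$\iota$ identifies $\Map_*(Q_T^r,A_T)$ with $\Map_*((\CP^\infty)^r,A(T))$. By
\eqref{eq:end},
\[
  \Hom(Q_T,A_T)\simeq\Hom(\CP^\infty,A(T))=\Omega^2A(T).
\]
As functors of $T'$, the two sides are corepresented by $C(Q)[u^{-1}]$ and
$\Lambda\otimes\MUP$. This gives the first isomorphism. Under it
$\chi=\phi\circ\iota$, whence the formula for $y$. Restricting that formula to $\CP^1$
gives $b=c_0u$, and the second isomorphism follows from Lemma~\ref{lem:bott}.
\end{proof}

\subsection{A criterion for evenness}

\begin{proposition}\label{prop:criterion}
Each of the following conditions implies the next.
\begin{enumerate}
\item The ring $I(F_L)$ is discrete.
\item The map $(\pi_0I(Q))[u^{\pm1}]\to\pi_*(K\otimes\MUP)$ is bijective.
\item The ring $K$ is even, and $R_0\to\pi_0K$ is bijective.
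\end{enumerate}
\end{proposition}

\begin{proof}
Assume (i). By \eqref{eq:bc}, $I(Q)/u$ is discrete, so
$u:\pi_{n-2}I(Q)\to\pi_nI(Q)$ is bijective for all $n\geq1$. As $I(Q)$ is connective,
$\pi_*I(Q)=(\pi_0I(Q))[u]$. Now (ii) follows from Proposition~\ref{prop:MUP}.

Assume (ii). The $R_0$-algebra $\pi_0I(Q)$ classifies a formal group law together with
an isomorphism $\sum_ic_ix^{i+1}$ from it to the law of $A_0$. The series determines
the law, so $\pi_0I(Q)=R_0[c_0^{\pm1},c_1,\dots]$. By \ref{in:MUP} and the formula for
$y$, the map in (ii) takes the form
\[
  R_0[c_0^{\pm1},c_1,\dots][u^{\pm1}]\longrightarrow(\pi_*K)[c_0^{\pm1},c_1,\dots],
  \qquad c_i\mapsto c_i .
\]
Its bijectivity in odd degrees and in degree zero gives (iii).
\end{proof}

\subsection{Multiplicative case}

\subsubsection{Proof of Theorem~\ref{thm:main}(i)}
Here $U=\Gm=\Spec\bS[\bZ]$, and $1+t$ is the generator of $\bZ$. We have
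$\Lambda=\bS[\CP^\infty]$, and $1+y$ is the tautological map
$\CP^\infty\to\Omega^\infty\bS[\CP^\infty]$.

The ring $\Lambda\otimes\MUP$ is even. Its $\pi_0$ is the continuous dual of the Hopf
algebra $L[[x]]$, with basis $e_i$ dual to $x^i$, and $1+y=\sum_ie_ix^i$. By classical
Cartier duality, this series is the universal homomorphism from $F_L$ to $\Gm$. Thus
$\pi_0C(Q)\to\pi_0(\Lambda\otimes\MUP)$ is bijective. Inverting $c_0$ gives condition
(ii) of Proposition~\ref{prop:criterion}, so $\pi_*K=\bZ[b^{\pm1}]$.

The inclusion of lines into vector spaces induces a ring map $\bS[\CP^\infty]\to\KU$.
It sends $b$ to the reduced class of the tautological line bundle on $\CP^1$. By Bott
periodicity, it induces an isomorphism $K\simeq\KU$. \qed

\section{The elliptic case}\label{sec:elliptic}

Let $\Spec R\to\Mell$ be \'etale, and let $A=E$ be the curve it classifies, equipped
with a coordinate. We will prove:

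\begin{theorem}\label{thm:discrete}
The ring $I(F)$ is discrete when $F$ is $\Gah$ over $\bQ$, or $\Gmh$ over $\bF_p$, or
a formal group law of height $2$ over $\bF_p$.
\end{theorem}

We first deduce the main theorem from it.

\subsection{Reduction to height strata}

\subsubsection{Proof of Theorem~\ref{thm:main}(ii)}
We claim that $P:=I(F_L)$ is discrete. Let $v_1,v_2\in L$ be the coefficients of $x^p$
and $x^{p^2}$ in the $p$-series of $F_L$. Let $B$ be one of the rings
\[
  L\otimes\bQ, \qquad (L/p)[v_1^{-1}], \qquad (L/(p,v_1))[v_2^{-1}].
\]
By \ref{in:Lazard}, after a faithfully flat extension of $B$, the law $F_L$ becomes
isomorphic to a base change of one of the laws in Theorem~\ref{thm:discrete}. So
$P\otimes_LB$ is discrete by \eqref{eq:bc}. The sequence $p,v_1$ is regular in $L$.
Moreover $v_2$ is already invertible on $P/(p,v_1)$, since elliptic curves have height
at most $2$. Hence the modules
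\[
  P\otimes\bQ, \qquad (P/p)[v_1^{-1}], \qquad P/(p,v_1)
\]
are discrete.

Fix $i>0$. Discreteness of the third module shows that $v_1$ is injective on
$\pi_i(P/p)$. Discreteness of the second then gives $\pi_i(P/p)=0$. As this holds for
all $i>0$, every prime is injective on $\pi_iP$. Discreteness of the first module now
gives $\pi_iP=0$, which proves the claim.

By Proposition~\ref{prop:criterion}, $\pi_*K=R_0[b^{\pm1}]$. Lemma~\ref{lem:fg} then
makes $K$ an elliptic spectrum for $E_0$, and Lemma~\ref{lem:bott} identifies it with
the ring classifying orientations of $E$.

By \ref{in:moduli}, every affine scheme \'etale over $\Mell^\heartsuit$ is the
truncation of a unique $\Spec R$ \'etale over $\Mell$. Coordinates exist
Zariski-locally on it, and $K$ is quasi-coherent. The maps $R_0\to\pi_0K$ and $\chi$
are natural in $R$ and independent of the coordinate. An isomorphism between two
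localizations of $\Lambda$, as $\Lambda$-algebras, is unique. So the local conclusions
glue, naturally in $R$. \qed

\subsection{The cotangent complex}

\subsubsection{}\label{sssec:setup}
Let $k$ be $\bQ$ or $\bF_p$. Let $H$ be a formal group over $k$, or the product of one
with the constant group $\bQ_p/\bZ_p$. Suppose that a connective $k$-algebra $J$
corepresents an open subfunctor of
\[
  T\longmapsto\{\text{a map $R\to T$ and a homomorphism $H_T\to E_T$}\}.
\]
Over $B:=\pi_0J$ we then have a classical elliptic curve and a homomorphism to it. We
denote these simply by $\phi:H\to E$.

Fix a discrete $B$-module $W$ and an integer $n\geq0$. Let $B':=B\oplus W[n+1]$ be the
trivial square-zero extension. On the site of flat, finitely presented $B$-algebras,
define an fppf sheaf of connective $\bZ$-modules by
\[
  N(T):=\fib\bigl(E(T\otimes_BB')\to E(T)\bigr).
\]
The splitting of $B'\to B$ gives $E(T\otimes_BB')\simeq E(T)\times N(T)$. If $e$
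denotes the zero section, then
\begin{equation}\label{eq:N}
  N(T)\simeq\Map_B\bigl(e^*\LL_{E/B},\,T\otimes_BW[n+1]\bigr).
\end{equation}
This is an equivalence of loop spaces, being obtained by looping the same formula for
$n+1$. So it respects addition on all homotopy groups.

\begin{lemma}\label{lem:tangent}
There is an equivalence
\[
  \Map_B(\LL_{J/k}\otimes_JB,\,W[n])\simeq
  \fib\bigl(\phi^*:\Hom(E,N)\to\Hom(H,N)\bigr).
\]
\end{lemma}

\begin{proof}
The left side is the loop space, at the trivial lift, of the space of lifts of $J\to B$
to $B'$. Since $\Spec R\to\Mell$ is \'etale, such lifts are the deformations of the
pair $(E,\phi)$ to $B'$. The left side is thus the space of automorphisms of
$(E_{B'},\phi_{B'})$ that are trivialized over $B$. An endomorphism of $E_{B'}$ which
restricts to the identity over $B$ is invertible. So this space is the fibre over
$\phi_{B'}$ of
\[
  \phi^*:\Hom(E_{B'},E_{B'})_{\mathrm{id}}\longrightarrow\Hom(H_{B'},E_{B'})_{\phi},
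\]
where the subscripts denote fibres of restriction to $B$.

Let $G$ be $E$ or $H$. By adjunction, a homomorphism $G_{B'}\to E_{B'}$ is a
homomorphism from $G$ to $T\mapsto E(T\otimes_BB')$. As Zariski sheaves, the powers of
$G$ are colimits of flat, finitely presented affine $B$-schemes. By \eqref{eq:end} we
may therefore compute on our site, and we obtain
\[
  \Hom(G_{B'},E_{B'})\simeq\Hom(G,E)\times\Hom(G,N),
\]
naturally in $G$. Restriction to $B$ is the first projection, and the lemma follows.
\end{proof}

\subsection{Characteristic $p$}

\subsubsection{The Igusa cover}\label{sssec:Igusa}
If $F$ has height $2$, put $H:=F$ and $J:=I(F)$.

If $F=\Gmh$, put $H:=\Gmh\times\bQ_p/\bZ_p$. Over $I(F)$, homomorphisms
$\bQ_p/\bZ_p\to E$ are classified by the affine scheme $\varprojlim_mE[p^m]$. The map
$[p]:E\to E$ is finite and faithfully flat, because $E$ is flat and this holds on
truncations. The transition maps of the tower are base changes of $[p]$. Since $E$ is
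ordinary over $I(F)$, the complement of the zero section in $E[p]$ is open and closed,
and it surjects onto $\Spec I(F)$. Let $\Spec J$ be its preimage in
$\varprojlim_mE[p^m]$.

In both cases $J$ is faithfully flat over $I(F)$ and has the form considered in
(\ref{sssec:setup}). A homomorphism of classical $p$-divisible groups is invertible if
it is so on geometric fibres. Hence $B=\pi_0J$ classifies, on discrete
$\bF_p$-algebras $T$, a map $R_0\to T$ together with an isomorphism
$\phi:H_T\simeq E_T[p^\infty]$.

\begin{lemma}\label{lem:perfect}
The ring $B$ is perfect.
\end{lemma}

\begin{proof}
Let $\mathcal{Y}$ be the classical stack over $\bF_p$ of elliptic curves $E$ with an
isomorphism $\phi:H\simeq E[p^\infty]$. As $H$ is defined over $\bF_p$, we have
$H^{(p)}=H$, and the Frobenius $\mathrm{Fr}$ of $\mathcal{Y}$ sends $(E,\phi)$ to
$(E^{(p)},\phi^{(p)})$.

The Verschiebung $V:H\to H$ is an isogeny. Define $\Psi:\mathcal{Y}\to\mathcal{Y}$ by
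sending $(E,\phi)$ to $E/\phi(\ker V)$, with the trivialization induced by $\phi$ and
by $H/\ker V\simeq H$. Naturality of Verschiebung gives
$V_E\circ\phi^{(p)}=\phi\circ V$. So $V_E:E^{(p)}\to E$ induces an isomorphism
$\Psi\circ\mathrm{Fr}\simeq\mathrm{id}$. Frobenius commutes with every morphism, so
also $\mathrm{Fr}\circ\Psi\simeq\mathrm{id}$.

Finally, $\Spec B\to\mathcal{Y}$ is a base change of $\Spec R_0\to\Mell^\heartsuit$. It
is representable and \'etale, so its relative Frobenius is invertible. Hence the
Frobenius of $B$ is invertible.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:discrete} over $\bF_p$}
By Lemma~\ref{lem:tangent},
\[
  \Map_B(\LL_{J/\bF_p}\otimes_JB,\,W[n])\simeq\Hom\bigl(E/E[p^\infty],\,N\bigr).
\]
Multiplication by $p$ is invertible on the fppf sheaf $E/E[p^\infty]$. By
\eqref{eq:N}, the sheaf $N$ is truncated and its homotopy sheaves are killed by $p$.
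The right side is therefore contractible. As $W$ and $n$ are arbitrary, the connective
module $\LL_{J/\bF_p}\otimes_JB$ vanishes.

We also have $\LL_{B/\bF_p}\simeq0$, by Lemma~\ref{lem:perfect} and \ref{in:perfect}.
So $J$ is discrete by \ref{in:cot}, and $I(F)$ is discrete by faithful flatness. \qed

\subsection{Characteristic zero}

\subsubsection{}
We now apply (\ref{sssec:setup}) with $H=\Gah$ and $J=I(\Gah)$. Over a discrete
$\bQ$-algebra, an isomorphism $\Gah\simeq\widehat{E}$ is determined by its derivative,
which can be any unit. So $B=(R_0\otimes\bQ)[c_0^{\pm1}]$ is smooth over $\bQ$. In
characteristic zero the cotangent complex of a smooth morphism is its module of
differentials. Thus $\LL_{B/\bQ}$ is discrete, and \eqref{eq:N} reads
\[
  N\simeq\OO\otimes_BW'[n+1], \qquad W':=\operatorname{Lie}(E)\otimes_BW .
\]

\begin{lemma}\label{lem:weights}
The space $\Hom(E,N)$ has homotopy only in degree $n$. The space $\Hom(\Gah,N)$ has
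homotopy only in degree $n+1$.
\end{lemma}

\begin{proof}
Let $G$ be $E$ or $\Gah$. By \eqref{eq:end}, $\Hom(G,N)$ is the space of natural
transformations, between functors $\mathrm{Lat}\to D(\bZ)$, from the inclusion
$M\mapsto M$ to
\[
  M\longmapsto R\Gamma(G^M,\OO\otimes_BW')[n+1].
\]
For $G=E$, the $j$-th cohomology group of $R\Gamma(G^M,\OO\otimes_BW')$ is
$\bigwedge^j_B(M\otimes_\bZ H^1(E,\OO))\otimes_BW'$. For $G=\Gah$, the cohomology is
$\prod_j\operatorname{Sym}^j(M)\otimes_\bZ W'$, in degree zero.

Multiplication by $2$ is an endomorphism of the identity functor of $\mathrm{Lat}$. It
therefore induces an endomorphism $\psi$ of each functor $\mathrm{Lat}\to D(\bZ)$,
commuting with all natural transformations. On the inclusion functor, $\psi=2$. So there
are no nonzero maps, in any degree, from the inclusion to a functor on which $\psi-2$ is
invertible. On the $j$-th terms above, $\psi=2^j$. We may thus discard all terms with
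$j\neq1$, using truncations for $E$ and the product decomposition for $\Gah$.

What remains is an additive functor $\mathrm{Lat}\to D(\bQ)$, and we may replace the
inclusion by $M\mapsto M\otimes_\bZ\bQ$. Evaluation at $\bZ$ identifies such additive
functors with modules over $\bZ\otimes_{\bS}\bQ=\bQ$. Hence
\[
  \Hom(E,N)\simeq H^1(E,\OO)\otimes_BW'[n], \qquad \Hom(\Gah,N)\simeq W'[n+1].
  \qedhere
\]
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:discrete} over $\bQ$}
By Lemmas~\ref{lem:tangent} and~\ref{lem:weights}, the space
$\Map_B(\LL_{J/\bQ}\otimes_JB,W[n])$ is connected for $n\geq1$. That is,
$\Ext^n_B(\LL_{J/\bQ}\otimes_JB,W)=0$ for all $n\geq1$ and all discrete $W$. A
connective module with this property is projective \cite[Prop.~7.2.2.6]{HA}, and in
particular discrete. The map $\LL_{J/\bQ}\otimes_JB\to\LL_{B/\bQ}$ is then a map of
discrete modules which is bijective on $\pi_0$. So $J$ is discrete by \ref{in:cot}. \qed

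\appendix

\section{Euler periodization and good moduli spaces}\label{app}

\subsection{Euler periodization}

We use the definitions of \cite[\S\S 6--7]{BK}, over a perfect base $S$. Let
$\mathsf{e}:S\to B\check{A}$ be the quotient map. For an ind-perfect complex
$\mathcal{F}$ on $B\check{A}$, the Euler map $\alpha$ is the map from $\mathcal{F}$ to
the cofibre of the counit $\mathsf{e}_\sharp\mathsf{e}^*\mathcal{F}\to\mathcal{F}$.
Invariants and coinvariants are extended by colimits from perfect complexes. The Tate
construction is the cofibre of the norm map from twisted coinvariants to invariants. By
construction, the norm is linear over perfect complexes on $S$ and invertible on
$\mathsf{e}_\sharp\OO_S$. The following is proved in \cite[\S 7.4]{BK}. Our argument is
the standard one from equivariant homotopy theory \cite{GM}.

\begin{theorem}
There are canonical isomorphisms
\[
  \mathcal{F}^{t\check{A}}\simeq(\mathcal{F}[\alpha^{-1}])^{t\check{A}}
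  \simeq(\mathcal{F}[\alpha^{-1}])^{h\check{A}}.
\]
\end{theorem}

\begin{proof}
The Tate construction is linear and preserves colimits, so it kills the image of
$\mathsf{e}_\sharp$. It therefore inverts $\alpha$, which gives the first isomorphism.

The counit has a section after applying $\mathsf{e}^*$, so $\mathsf{e}^*\alpha=0$ and
$\mathsf{e}^*(\mathcal{F}[\alpha^{-1}])=0$. As $\mathsf{e}^*$ is conservative on
quasi-coherent sheaves, $\mathcal{F}[\alpha^{-1}]$ maps to zero in
$\mathrm{QCoh}(B\check{A})$. Coinvariants factor through that category, because they
are a left adjoint there. So the source of the norm map of $\mathcal{F}[\alpha^{-1}]$
vanishes, which gives the second isomorphism.
\end{proof}

\subsection{Good moduli spaces}

Here all stacks are classical, over an algebraically closed field. Let $G$ be a smooth
affine linearly reductive group, $T$ a maximal torus, and $W=N_G(T)/T$. Let
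$\mathfrak{L}(G)$ be the stack of $G$-bundles on the dual $\check{E}$ of an elliptic
curve $E$ whose associated vector bundles are all semistable of degree zero. Bouaziz and
Khan identify it with the truncated elliptic loop space of $BG$, a step we do not
reprove. They obtain the following in \cite[\S\S 11.4--11.5]{BK}. The connected case goes
back to Laszlo \cite{Laszlo} and Friedman--Morgan--Witten. For the use of framed
bundles, compare \cite{FGL}.

\begin{theorem}
The stack $\mathfrak{L}(G)$ has a separated good moduli space $\mathfrak{M}$ of finite
type. The component $\mathfrak{M}^\circ$ of the trivial bundle is
$(E\otimes_\bZ X_*(T))/\!\!/W$.
\end{theorem}

\begin{proof}
Embed $G$ in $\GL_n$. Semistable bundles of degree zero on $\check{E}$ are closed under
sums, summands, duals and tensor products. So $\mathfrak{L}(G)$ is the preimage of
$\mathfrak{L}(\GL_n)$, and is open in the smooth stack $\Bun_G$. Write
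$\mathfrak{L}(G)=Z_G/G$, where $Z_G$ classifies bundles framed at the origin.

By the Fourier--Mukai transform, $Z_{\GL_n}$ classifies sheaves of length $n$ on $E$
with a basis of global sections. Those supported in an affine open $U$ form the affine
scheme of algebra maps $\OO(U)\to\mathrm{Mat}_n$. Hence the support map
$Z_{\GL_n}\to\operatorname{Sym}^nE$ is affine of finite type. So is
$Z_G\to Z_{\GL_n}$: it classifies sections over $\check{E}$, prescribed at the origin,
of a bundle whose fibre $\GL_n/G$ is affine by Matsushima's theorem. The relative
spectrum over $\operatorname{Sym}^nE$ of the $G$-invariant functions on $Z_G$ is
therefore a good moduli space, separated and of finite type. It is normal because $Z_G$
is smooth.

In positive characteristic, $G^\circ=T$ by Nagata's theorem. The trivial component of
$\mathfrak{L}(G)$ is then $\mathfrak{L}(T)/W$, and the second claim follows.

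In characteristic zero, consider the proper map
$\nu:(E\otimes_\bZ X_*(T))/\!\!/W\to\mathfrak{M}^\circ$. Framed $T$-bundles of degree
zero give $T$-fixed points of $Z_G$. They can be recovered from these points, as the
weight summands of the associated vector bundle. The orbit of a $T$-fixed point in an
affine $G$-variety is closed. Two such points in one orbit are conjugate under
$N_G(T)$, by conjugacy of maximal tori in the stabilizer. So $\nu$ is injective.

The map $\Bun_T\to\Bun_G$ is \'etale at any degree zero bundle whose root line bundles
are all nontrivial, since those line bundles have no cohomology. The trivial component
of $\mathfrak{L}(G)$ is irreducible, so $\nu$ is dominant and hence bijective. It is an
isomorphism by Zariski's main theorem.
\end{proof}

\end{document}
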